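\documentclass[11pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ta}{\tilde a}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Area-minimising submanifolds of Euclidean space with prescribed topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every sufficiently large dimension, each closed connected oriented manifold with one point removed is diffeomorphic to a properly embedded area-minimising submanifold of a Euclidean space. These submanifolds have Euclidean volume growth. Their tangent cone at infinity is the cone over a round sphere embedded by spherical harmonics, and any finite number of diffeomorphism types can be realised with the same cone.
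\end{abstract}

\section{Introduction}

Complete area-minimising submanifolds of $\R^N$ with Euclidean volume growth are the local models for the degeneration of smooth minimisers. Their topology is what can disappear into a singular point. The principal known sources of such submanifolds $M^n$ all restrict this topology:
\begin{enumerate}
\item An oriented hypersurface is stably parallelisable.
\item A complex submanifold has no homology above degree $n/2$ \cite{AF}.
\item A special Lagrangian submanifold has trivial $TM\otimes\mathbb C$ (cf.~\cite{HL}).
\end{enumerate}
This raises the question whether minimising area restricts the topology at all once the codimension is free. In its most basic form the question concerns manifolds with one spherical end: \emph{for which closed oriented manifolds $X$ is $X\setminus\{\mathrm{pt}\}$ an asymptotically conical area-minimising submanifold of some $\R^N$?}

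We answer this in all dimensions $n\geq n_0$, where $n_0$ is a universal constant: \emph{every connected $X$ occurs} (Theorem~\ref{thm:main}). The asymptotic cone can be taken to be the cone over the standard minimal embedding of $S^{n-1}$ of any sufficiently large odd degree. Our method does not cover small dimensions.

The submanifold has two parts. Its core is a thin minimal neighbourhood of a spine of $X$. Along the boundary of the core we add a rapidly oscillating map whose amplitude grows from nearly zero to infinity, and this turns a collar of the boundary into a conical end. Section~\ref{sec:background} collects what we need about calibrations and spherical harmonics, and describes the model for this transition. In Section~\ref{sec:perturb} we glue the pieces and perturb the result to a minimal submanifold, using a linear estimate that is uniform in the frequency and in the codimension. Section~\ref{sec:calibrate} calibrates the core and the end by two separate forms. Their supports overlap, but only where the two forms are so close to orthogonal that their sum is still a calibration. Section~\ref{sec:examples} gives examples, and Appendix~\ref{sec:appendix} solves the differential inequality behind the calibration of the end.

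There is a large literature on related realisation problems. Hardt and Simon \cite{HS} and Chan \cite{Chan} construct minimising hypersurfaces asymptotic to minimising hypercones. Lawlor's criterion \cite{Lawlor} yields many singular minimising cones in high codimension, and Zhang \cite{ZhangCones} shows that every closed embedded minimal submanifold of a sphere is a factor of the link of such a cone. If the ambient metric may be chosen, there are very general realisation theorems \cite{ZhangPairs,Liu}. For submanifolds that are only required to be minimal, see \cite{AFL} in dimension two and \cite{AP,DZ} in higher dimensions. We know of no earlier construction of complete Euclidean minimisers with arbitrarily prescribed $X$. Our calibrations build on Lawlor's retractions and vanishing calibrations \cite{Lawlor}. The oscillation along the boundary is in the spirit of Nash's twist \cite{Nash} and of the Riemann--Hilbert deformations of minimal surfaces \cite{AFL}.

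\section{Background}\label{sec:background}

Throughout, $n=m+1$ is large. Norms of linear maps are Hilbert--Schmidt norms. For a submanifold with shape operators $A_\nu$ we put $\fa\coloneqq\max_{|\nu|=1}|A_\nu|$. The constants $c,C>0$ are universal, and in particular independent of $m$; any dependence is shown by a subscript.

\subsection{Calibrations and retractions}

We say that a measurable $n$-form $\phi$ on $\R^N$ \emph{calibrates} an oriented, properly embedded submanifold $M$ if $d\phi=0$ as a distribution, $\phi$ has comass at most $1$ almost everywhere, and near almost every point of $M$ the form is continuous and restricts to $\vol_M$. Mollifying $\phi$ and applying Stokes' theorem as in \cite{HL} shows that $M$ is then \emph{area-minimising}: every compact domain in $M$ has least mass among the compactly supported normal currents with the same boundary.

Let $\Pi$ be a locally Lipschitz map from an open set in $\R^N$ to $M$. Then $\Pi^*\vol_M$ is simple, and its comass is the $n$-dimensional Jacobian $J\Pi$. If $B\subset M$ is closed, then $\Pi^*(1_B\vol_M)$ is a closed form, because $1_B$ is a bounded pointwise limit of smooth functions. For a linear map $L$, the inequality of arithmetic and geometric means bounds the product $JL$ of the $n$ largest singular values by
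\begin{equation}\label{eq:amgm}
JL\leq\exp\tfrac12(|L|^2-n).
\end{equation}

\begin{lemma}\label{lem:first}
Let $\Pi$ be a smooth retraction onto a minimal submanifold $M$ whose fibres meet $M$ orthogonally. Then $J\Pi=1$ and $d(J\Pi)=0$ along $M$.
\end{lemma}
\begin{proof}
Along $M$ the form $\phi=\Pi^*\vol_M$ is the unit covector dual to $TM$. For a normal field $\nu$, Cartan's formula gives $(\mathcal L_\nu\phi)|_M=0$. The left side equals $(\partial_\nu|\phi|-\langle H,\nu\rangle)\vol_M$.
\end{proof}

The next lemma is a quantitative form of the familiar fact that two orthogonal planes of dimension at least two are calibrated by the sum of their volume forms (cf.~\cite{Morgan}).

\begin{lemma}\label{lem:two}
Let $\phi_1,\phi_2$ be simple unit $n$-covectors with planes $P_1,P_2$. Suppose that all angles between $P_1$ and some hyperplane $P_2'\subset P_2$ are at least $\pi/2-\vartheta$, where $\vartheta\leq1/10$. If $k\coloneqq\lfloor n/2\rfloor-1\geq9$, then $|\phi_1(P)|+|\phi_2(P)|\leq1+(2\vartheta)^k$ for every $n$-plane $P$.
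\end{lemma}
\begin{proof}
Let $\alpha$ be the $(k+1)$-st smallest principal angle between $P$ and $P_1$. Then $|\phi_1(P)|\leq\cos^k\alpha$, which suffices if $\alpha+\vartheta\geq\pi/2$. Otherwise, note that $P$ contains a $k$-dimensional space of vectors which are within angle $\alpha$ of $P_1$ and perpendicular to the line $P_2\ominus P_2'$. Hence $|\phi_2(P)|\leq\sin^k(\alpha+\vartheta)$. The sum of the two bounds is invariant under $\alpha\mapsto\pi/2-\vartheta-\alpha$, so we may assume $\alpha\leq\pi/4$. If $\alpha\leq\vartheta$, we are done. If not, then $\sin(\alpha+\vartheta)\leq\min(2\sin\alpha,\frac45)$, and so $\sin^k(\alpha+\vartheta)\leq\sin^2\alpha$.
\end{proof}

\subsection{Spherical harmonics}

Let $l$ be odd and let $(\Sigma,g)$ be the round $m$-sphere of radius $\sqrt{l(l+m-1)}$. Let $V=V_l$ be the space of spherical harmonics of degree $l$. The standard equivariant map $Y\colon\Sigma\to V$ (see \cite{dCW}) satisfies
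\[ |Y|=1,\qquad \Delta Y=-Y,\qquad Y^*g_V=g/m. \]
By homogeneity and elliptic estimates, $|\nabla^kY|\leq C_{m,k}$ independently of $l$.

\begin{lemma}\label{lem:Y}
The following hold for large $m$ and $l$.
\begin{enumerate}
\item $\nabla^2Y=-\frac1m g\,Y+B$, where $B$ is trace-free, perpendicular to $Y$ and $dY$, and satisfies $|\langle B,v\rangle|\leq\sqrt2|v|/m$ for all $v\in V$.
\item If $r\leq\sqrt m/6$ and $\dist(y,y')\geq r$, then $|Y(y)-Y(y')|\geq r/(2\sqrt m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Bochner's formula gives $|B|\leq1$. By Schur's lemma, $B$ is a homothety on the space of trace-free symmetric tensors, whose dimension is at least $m^2/2$. This proves the first point.

Let $\gamma$ be a unit speed geodesic and $k(t)\coloneqq\langle Y(\gamma(0)),Y(\gamma(t))\rangle$. The curve $Y\circ\gamma$ has speed $m^{-1/2}$ and acceleration at most $3/m$. Therefore $|k'(r)|\leq3r/m$ and $1-k(r)^2\geq(r/\sqrt m-3r^2/2m)^2\geq r^2/2m$. It follows that $k^2+k'^2\leq1-r^2/4m$ at $t=r$. The radial form of $\Delta k=-k$ shows that $k^2+k'^2$ decreases up to the equator. Since $k$ is odd about the equator and positive on $[0,r]$, we get $k\leq1-r^2/8m$ from $t=r$ to the antipode.
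\end{proof}

Thus $Y$ is an embedding whose normal injectivity radius is at least $c_m$. We denote the minimal cone over $Y(\Sigma)$ by $\mathbf C_l\subset V$.

\subsection{The model transition}

For $f\in\R$ define
\[ a\coloneqq(1+f^2/m)^{1/2},\qquad W\coloneqq a^m,\qquad S(f)\coloneqq\int_0^{|f|}\sqrt{W^2-1}, \]
and for $f>0$ put $\xi(f)\coloneqq-\int_f^\infty 1/S'$. The function $S'^2$ is a polynomial in $f^2$ with positive coefficients, and $(aS')'\geq S'/\sqrt2$ for $f\geq1$. Hence, for $f\geq0$,
\begin{equation}\label{eq:S}
S'\geq\max(f,f^2/2),\qquad S''\geq1,\qquad S\leq fS'/2,\qquad S\leq2aS'.
\end{equation}
The map $\xi\colon(0,\infty)\to(-\infty,0)$ is an increasing diffeomorphism with $\xi(1)\geq-2$. The functions $S'/f$ and $\xi-\log f$ extend to smooth even functions, which converge smoothly on compact sets as $m\to\infty$.

\begin{example}\label{ex:model}
Consider
\[ Q_{\rm mod}\coloneqq\{(x,y,fY(y))\}\subset\R\times\Sigma\times V\qquad\text{and}\qquad M_{\rm mod}\coloneqq Q_{\rm mod}\cap\{x=\xi(f)\}. \]
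The metric of $Q_{\rm mod}$ is $dx^2+df^2+a^2g$. Its second fundamental form vanishes on the $(x,f)$-planes and equals $fB/a^2$ on unit $y$-directions. The remaining entries pair $\partial_f$ with the $y$-directions; they are mutually orthogonal and have length $1/(\sqrt m a^2)$. So every shape operator of $Q_{\rm mod}$ is trace-free on the $y$-directions and satisfies
\begin{equation}\label{eq:AQ}
|A_\nu|\leq2|\nu|/(\sqrt m\,a).
\end{equation}
Put $s\coloneqq S'/W$, $b\coloneqq W'/W=f/a^2$ and $\kappa\coloneqq b/W$. On $M_{\rm mod}$ we have $|df|=s$, and a function $h(f)$ has Laplacian $s^2h''+bh'$. It follows that $x$ and $fY$ are harmonic. The projection to $\Sigma$ is harmonic too, so $M_{\rm mod}$ is minimal. It approaches $\R\times\Sigma$ exponentially as $x\to-\infty$, and its $V$-component is the cone $\mathbf C_l$.

The principal curvatures of $M_{\rm mod}$ in $Q_{\rm mod}$ are $\kappa,-\kappa/m,\dots,-\kappa/m$. Using $s^2\geq1-a^{-2}$, $s\geq f/W$ and $s^2W\geq f^2/2$, we obtain
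\begin{equation}\label{eq:amodel}
\fa^2\leq\kappa^2+\frac{5s^2}{ma^2}\qquad\text{and}\qquad\kappa^2\leq\frac{2s^2}W.
\end{equation}
\end{example}

\begin{lemma}\label{lem:super}
On $M_{\rm mod}$ the function $h_0\coloneqq W^{-1}+\frac1{10}a^{-1/8}$ satisfies $(\Delta+\fa^2)h_0\leq-c_ms^2a^{-17/8}$.
\end{lemma}
\begin{proof}
We have $b'=(1-f^2/m)/a^4$. The formula for $\Delta$ and \eqref{eq:amodel} give
\begin{align*}
(\Delta+\fa^2)W^{-1}&\leq\frac{s^2}W\Big(\frac5{ma^2}-b'\Big),\\
(\Delta+\fa^2)a^{-1/8}&\leq a^{-1/8}\Big(\kappa^2+\frac1{ma^2}\Big(6s^2-\frac{f^2}{16a^2}\Big)\Big).
\end{align*}
For $f\leq\sqrt m/2$ the first line is at most $-s^2/3W$, while $\kappa^2/10\leq s^2/5W$. The innermost bracket is at most $-1$ if $f\geq12$. For $f\leq12$ its contribution is at most $s^2/m$, which is absorbed when $m$ is large. For $f\geq\sqrt m/2$ we have $f^2/a^2\geq m/5$ and $W\geq a(5/4)^{(m-1)/2}$. The second line is then at most $-ca^{-17/8}$ and dominates the first.
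\end{proof}

\section{Perturbing to a minimal submanifold}\label{sec:perturb}

From now on $X$ is a closed connected oriented $n$-manifold, $E\coloneqq\R^{2n}$ and $\R^N\coloneqq E\oplus V$.

\subsection{The core}

\begin{lemma}\label{lem:core}
There is an embedding $X\subset E$ such that for every $\eta>0$ some open set $U\subset X$ has the following properties.
\begin{enumerate}
\item $U$ is minimal in $E$.
\item Let $\theta\colon X\to[0,1]$ be measurable and zero outside $U$. Let $\theta'$ be the function with the same integral which is zero on $U$ and constant on $X\setminus U$. Then $\theta'\leq\frac12$, and $\Delta u_\theta=\theta-\theta'$ has a solution with $\|u_\theta\|_{C^1}\leq\eta$.
\item There is a round $m$-sphere which, for every $\delta>0$, has a smooth embedding $j$ into $U$ that changes the metric by at most $\delta$ in $C^0$. The image of $j$ bounds a ball in $X$ whose interior contains $X\setminus U$.
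\end{enumerate}
\end{lemma}
\begin{proof}
Start with any embedding, and let $Z$ be the cut locus of a point. It is a closed null set whose complement is diffeomorphic to $\R^n$. For a small normal field $w$, let $\mathcal M(w)=\mathcal M(0)+Lw+\mathcal N(w)$ be the mean curvature of its graph, projected to the normal bundle of $X$. Choose $\mu$ such that $L-\mu\colon W^{2,2n}\to L^{2n}$ is invertible, and a cut-off $\zeta$ equal to $1$ near $Z$. The equation $\mathcal M(w)=(1-\zeta)(\mathcal M(0)+\mu w)$ reads
\[ (L-\mu)w=-\zeta\mathcal M(0)-\mu\zeta w-\mathcal N(w). \]
If $\|\zeta\|_{L^{2n}}$ is small, the contraction principle gives a $C^1$-small solution, which is smooth by elliptic regularity. We replace $X$ by its graph. This is minimal near $Z$.

Every sufficiently small neighbourhood $U$ of $Z$ now satisfies the first point. It also satisfies the second, by the $W^{2,2n}$-estimate for $\Delta$. A large sphere in $X\setminus Z\cong\R^n$ lies in $U$ and encloses $X\setminus U$. Its inclusion is strictly short for a round metric of large radius. By the Nash--Kuiper theorem (\cite{Nash,Kuiper}, \cite[Section~2.4.9]{Gromov}) it is a uniform limit of isometric $C^1$-embeddings, and we let $j$ be a smoothing of one of them. The image bounds a ball by the smooth Schoenflies theorem in dimensions $n\geq5$ \cite[\S9]{Milnor}.
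\end{proof}

Our parameters are chosen in the following order. First comes a large universal constant $K$, which is needed in Section~\ref{sec:calibrate}, and $m$ is large depending on $K$. Given $X\subset E$ as in the lemma, let $A_0$ be the maximal norm of its second fundamental form. Choose $r_0\leq1/(4A_0)$ such that the nearest point projection $\pi_X$ is smooth, with Jacobian at most $\frac32$, up to distance $2r_0$. Put
\[ \lambda\coloneqq K^6(1+A_0^2)\qquad\text{and}\qquad\eta\coloneqq\min\{r_0/10,\,1/(K\lambda)\}, \]
and fix $U$. Then we choose $\delta$ small, and finally $l$ large.

Let $X_0\subset U$ be the complement of the open ball bounded by $j$. Its interior is diffeomorphic to $X\setminus\{\mathrm{pt}\}$. Let $u\coloneqq u_\theta$ for a smooth $\theta$ equal to $1$ near $X_0$. We now \emph{dilate $X$ by the factor $1/\eps$} for which the domain of $j$ becomes $\Sigma$, and keep all names. Thus $\eps\to0$ as $l\to\infty$, and
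\[ |u|\leq\eta,\qquad|\nabla u|\leq\eta\eps,\qquad\Delta u=\eps^2\ \text{ on }X_0. \]
Constants in $O(\cdot)$ may depend on everything except $\eps$. We write $o(1)$ for a quantity that becomes uniformly as small as we wish when first $\delta$ and then $\eps$ is chosen small.

\subsection{The approximate solution}

Let $\mathbf n$ be the outward conormal of $X_0$. We use the coordinates $(x,y)\mapsto\exp_{j(y)}(x\mathbf n)$ on the collar $|x|\leq\eps^{-3/4}$ of $\partial X_0$. For $x<0$ we put $f\coloneqq\xi^{-1}(x)$, so that $f\to\infty$ at $\partial X_0$. Inequalities such as $x\leq-2$ or $f\leq1$ are understood to include the part of $X_0$ outside the collar. Fix a cut-off function $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

Far out on the cone, $j$ has to be replaced by a harmonic function. Expand $j=\sum j_k$ in spherical harmonics. Let $\gamma_k=O(\eps^2k^2)$ be the non-negative exponent for which $f^{\gamma_k}j_k$ is harmonic for the cone metric $df^2+f^2g/m$, and define
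\[ D(f,y)\coloneqq\big(1-\chi(\eps^2f/2)\big)\Big(\sum_{k\leq\eps^{-1/4}}(\eps^2f)^{\gamma_k}j_k(y)-j(y)\Big). \]
This vanishes for $f\leq\eps^{-2}$. Since $\eps j$ is a fixed smooth map, the $\eps j_k$ decay rapidly in $k$. Hence, for all $i$ and $i'$,
\begin{equation}\label{eq:D}
(f\partial_f)^i\nabla_y^{i'}D=O\big(\eps(\eps^2f)^{1/8}\big).
\end{equation}

\begin{definition}
The map $\tilde\iota$ from the interior of $X_0$ to $E\oplus V$ is the inclusion outside the collar, and on the collar it is
\[ \tilde\iota(q)\coloneqq\big(q+D(f,y),\ \chi(\eps^{3/4}|x|)fY(y)\big). \]
We define a length scale $\sigma$ and a weight $\omega$ by
\[ \sigma\coloneqq a,\quad\omega\coloneqq\sigma^{-17/8}\quad\text{if }f>1;\qquad\sigma\coloneqq1+|x|,\quad\omega\coloneqq\sigma^{-3}+\eps^2\quad\text{if }f\leq1, \]
with $\sigma\coloneqq\eps^{-3/4}$ outside the collar. By $\|w\|_k(q)$ we denote the $C^{k,1/2}$-norm of $w$ on the ball of radius $c_m\sigma(q)$ about $q$ in the induced metric, with lengths in the domain measured in units of $\sigma(q)$.
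\end{definition}

\begin{lemma}\label{lem:error}
The map $\tilde\iota$ is a proper immersion with $\|A\|_k\leq C_{m,k}/\sigma$ and $\|H\|_4\leq o(1)\omega$. Its function $\fa^2$ exceeds that of $M_{\rm mod}$ by at most $o(1)\sigma^{-2}$ where $f>1$, and by at most $o(1)\sigma^{-3}+2A_0^2\eps^2$ where $f\leq1$.
\end{lemma}
\begin{proof}
On the collar the metric of $X$ differs from $dx^2+g$ by at most $\delta+O(\eps|x|)$, and the difference has derivatives $O(\eps)$. The second and higher derivatives of the coordinate map into $E$ are $O(\eps)$. We compute $H=\Delta\tilde\iota$ in three regions. In each, the same bounds hold for scaled derivatives.

Where $f\leq1$ we have $f\leq Ce^x$. Here $H$ vanishes if $f$ is replaced by $0$, because $X_0$ is minimal. It also vanishes if $X$ is replaced by $\R\times\Sigma$, because $M_{\rm mod}$ is minimal. So $|H|\leq o(1)(1+|x|)e^x$, apart from an exponentially small contribution of the cut-off.

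Where $1\leq f\leq2\eps^{-2}$, the induced metric differs from that of $M_{\rm mod}$ by a relative error $o(1)a^{-2}$. The second derivatives of $j$ and $D$ contribute $O(\eps a^{-2})$. Thus $|H|\leq o(1)a^{-3}+O(\eps a^{-2})\leq o(1)\omega$, as $\eps a^{1/8}=O(\eps^{3/4})$.

Where $f\geq2\eps^{-2}$, the map $\tilde\iota$ is harmonic for the cone metric up to a term $O(f^{1-m})$. By \eqref{eq:D}, the induced metric differs from the cone metric by a relative error $O(f^{-7/4})$. Hence $H=O(f^{-11/4})=o(1)\omega$.

The same comparisons show that $A$ agrees with its value on $M_{\rm mod}$ up to $o(1)/a$ for $f>1$. For $f\leq1$ it agrees with the sum of its values on $M_{\rm mod}$ and on $X$ up to $o(1)\sigma^{-3}$. This gives the other claims.
\end{proof}

\subsection{The linear estimate}

Let $L=\Delta^\perp+\sum\langle A_{ij},\cdot\,\rangle A_{ij}$ be the Jacobi operator of $\tilde\iota$. Let $u_1\geq0$ be a cut-off of the function $\chi(\eps^{3/4}|x|)/|x|$ which agrees with it for $x\leq-2$ and vanishes for $x\geq-1$. Since $x$ is harmonic on $M_{\rm mod}$ and $\eps\sigma=o(1)$ for $f\leq1$, the induced metric satisfies
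\begin{equation}\label{eq:u}
\Delta u_1\geq c\sigma^{-3}-o(1)\eps^2\qquad\text{and}\qquad\Delta u=\eps^2+o(1)\omega\qquad\text{for }x\leq-2.
\end{equation}

\begin{proposition}\label{prop:linear}
There is a linear right inverse of $L$ such that $\|z\|_4\leq\omega$ everywhere implies $\|L^{-1}z\|_6\leq C_m$ everywhere.
\end{proposition}
\begin{proof}
Extend $h_0$ to $X_0$ by cutting off $f$ as in $\tilde\iota$, and put $h\coloneqq(h_0-c_m'u_1)(1-\lambda u)$. For small $c_m'$ this function is comparable to $h_0$, and we claim that
\[ (\Delta+\fa^2)h\leq-c_m\omega. \]
For $x\geq-2$ this follows from Lemmas~\ref{lem:super} and~\ref{lem:error}, because the derivatives of $u$ contribute $o(1)\omega$. For $x\leq-2$ the same lemmas bound the contribution of $h_0$ by $o(1)\omega+4A_0^2\eps^2$. By \eqref{eq:u}, the functions $u_1$ and $u$ contribute at most $-c_m\sigma^{-3}-\lambda\eps^2/4+o(1)\omega$, after decreasing $\lambda/4$ to $c\lambda$ on the bounded range of $x$ where $h_0<1$. The gradient terms are $O(\eps\sigma^{-2})=o(1)\omega$. Since $\lambda\geq K^6A_0^2$, this proves the claim.

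Kato's inequality gives $(\Delta+\fa^2)|w|\geq-|Lw|$ wherever $w\neq0$. Suppose that $w$ vanishes on the boundary of a compact domain. Evaluating at a maximum of $|w|/h$ shows that $|w|\leq C_mh\sup(|Lw|/\omega)$. The Dirichlet problem is therefore uniquely solvable on every smooth compact domain.

As an $\R^N$-valued function, $w$ satisfies $\Delta w=Lw+A*\nabla w+(\nabla A+A*A)*w$. Schauder estimates for $\Delta$ hold for such functions with constants independent of $N$, as one sees by pairing with unit vectors. Since $\sigma^2\omega\leq C$, they give the stated bound in the interior of the domain. We exhaust by compact domains and take the limit along a fixed ultrafilter.
\end{proof}

\begin{theorem}\label{thm:minimal}
There is a smooth normal field $w$ with $\|w\|_6\leq o(1)$ such that $\iota\coloneqq\tilde\iota+w$ is a proper minimal immersion.
\end{theorem}
\begin{proof}
This is the usual fixed point argument of gluing constructions (cf., for instance, \cite[Section~3]{Gutwein}). We have to solve $H+Lw+\mathcal N(w)=0$. Rescaling by $\sigma$ and using Lemma~\ref{lem:error} gives, for small $w$ and $w'$,
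\[ \|\mathcal N(w)-\mathcal N(w')\|_4\leq C_m\sigma^{-3}(\|w\|_6+\|w'\|_6)\|w-w'\|_6. \]
The constant does not depend on $N$, because $\mathcal N$ is built from derivatives of $\tilde\iota$ and $w$ and their inner products. Since $\sigma^{-3}\leq\omega$, the map $w\mapsto-L^{-1}(H+\mathcal N(w))$ is a contraction of a ball of radius $o(1)$. Its fixed point is smooth by elliptic regularity.
\end{proof}

\section{Calibrating the submanifold}\label{sec:calibrate}

\begin{theorem}\label{thm:main}
There is a constant $n_0$ with the following property. Let $X$ be a closed connected oriented manifold of dimension $n\geq n_0$. For every sufficiently large odd $l$ there is a smooth, properly embedded, area-minimising submanifold $M\subset\R^{2n}\oplus V_l$ diffeomorphic to $X\setminus\{\mathrm{pt}\}$. As $r\to\infty$, the dilations $M/r$ converge in $C^1_{\rm loc}$ away from the origin, with multiplicity one, to $\{0\}\times\mathbf C_l$.
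\end{theorem}

We take $M$ to be the image of $\iota$ and regard $x$, $f$ and $y$ as functions on it. We cut $M$ along $\Gamma\coloneqq\{x=-K\}$ into the compact part $M_-\coloneqq\{x\leq-K\}$ and the end $M_+\coloneqq\{x\geq-K\}$.

\subsection{The calibration of the core}

Write points of $\R^N$ as $p=(p_E,v)$, and put $\pi_Xp\coloneqq\pi_Xp_E$ and $z\coloneqq\dist(p_E,X)$. On $X$ define
\[ e_0^2\coloneqq(K+\dist_X(\cdot,\partial X_0))^{-3}+\lambda\eps^2. \]
The part $M'\coloneqq\{x\leq-K+2\}$ of $M$ is a graph over $X$. Let $t$ be the norm of the difference between the orthogonal projections onto $T_pM'$ and $T_{\pi_Xp}X$. By Example~\ref{ex:model} and Theorem~\ref{thm:minimal}, both $t$ and the distance to $X$ are at most $Ce^x+o(1)$, and $|A|\leq Ce_0$. These constants are independent of $m$ because $|dY|=1$ and $|\nabla^2Y|\leq1$. It follows that
\[ \mathbf e\coloneqq(t^2+e_0^2)^{1/2}\leq CK^{-3/2}\qquad\text{and}\qquad|\nabla\mathbf e|\leq C\mathbf e. \]
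In particular, $\mathbf e$ has comparable values at points a bounded distance apart. Let $\rho$ be the distance to $M'$ and $\pi$ the nearest point projection onto $M'$.

\begin{proposition}\label{prop:minus}
There is a closed form $\phi_-$ on $\R^N$ of comass at most $1$ with the following properties.
\begin{enumerate}
\item It is smooth near $M_-\setminus\Gamma$ and restricts there to $\vol_M$.
\item On $\{|v|\geq3\}$ it is the pull-back of a simple form on $E$. Where it is non-zero in this set, its comass is at most $1-e_0^2(\pi_Xp)$.
\item In the region $\dist(p_E,\partial X_0)<K^3$ it vanishes outside a relatively closed set $R_-$. Every $p\in R_-$ satisfies $x(\pi_Xp)\leq-K+CK^{-3/2}$. If also $\rho\leq1$, then $x(\pi p)\leq-K+C\rho^2/K^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{Step 1: a projection.} We work on the set $\mathcal O$ where $z<K^3+1$, $\pi_Xp\in X_0$ and $x(\pi_Xp)<-K+1$. The component $v$ is unrestricted. Let $\pi_0(p)$ be the point of $M'$ over $\pi_Xp$. At normal displacement $\nu$, a nearest point projection has differential $(1-A_\nu)^{-1}$ composed with the tangent projection. The shape operators of $X$ that occur on $\mathcal O$ are trace-free and have norm at most $Ce_0$, by the choice of $\lambda$. Those of $M'$ are trace-free too. Hence $|d\pi_0|^2\leq n+C\mathbf e^2$ on $\mathcal O$, and for $\rho\leq2$
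\[ |d\pi|^2\leq n+C\rho^2\mathbf e^2,\qquad d\pi(\nabla\rho)=0,\qquad|\pi-\pi_0|+|d\pi_0(\nabla\rho)|\leq C\mathbf e. \]
Put $P\coloneqq\chi(\rho/2)\pi+(1-\chi(\rho/2))\pi_0$. These bounds and the convexity of $|\cdot|^2$ give $|dP|^2\leq n+C\mathbf e^2$. The point $P$ lies within $C\mathbf e$ of $M'$, so \eqref{eq:amgm} yields $\log J(\pi\circ P)\leq C\mathbf e^2$.

\textbf{Step 2: decreasing the Jacobian.} Let $d_X$ be the distance to $X$ in $\R^N$. The Hessian of $d_X^2$ is $2(1-d\pi_X)$. Taking its trace over the minimal submanifold $M'$ gives $\Delta d_X^2\geq t^2/2-CA_0^2\eps^2d_X^2$. The estimates \eqref{eq:u} persist on $M'$, because $w$ changes the metric by $o(1)(\sigma^{-2}+\eps)$ in the scaled $C^1$-norm. The vector field $Z\coloneqq\nabla(d_X^2+u_1+\lambda u)$ on $M'$ therefore satisfies
\[ \operatorname{div}Z\geq c\,\mathbf e^2\qquad\text{and}\qquad|Z|\leq C(d_Xt+\sigma^{-2}+\lambda\eta\eps)\leq CK^{-1/2}\mathbf e. \]
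Let $\Phi$ be its flow. For a constant $\Lambda$ and $\varrho\coloneqq\min(\rho^2,1)$ define
\[ \Pi_-\coloneqq\Phi_{-\Lambda\varrho}\circ\pi\circ P. \]
For $\rho<1$ its differential is $d\Phi_{-\Lambda\varrho}\circ(d\pi-\Lambda Z\otimes d\varrho)$, and the second factor has squared norm $|d\pi|^2+4\Lambda^2\rho^2|Z|^2$. For $\rho>1$ we use Step~1. In both cases
\[ \log J\Pi_-\leq(-c\Lambda+C+C\Lambda^2/K)\varrho\,\mathbf e^2\leq-10\varrho\,e_0^2, \]
if first $\Lambda$ and then $K$ is a large universal constant.

The set $R_-\coloneqq\Pi_-^{-1}(M_-)$ satisfies the inequalities in the third point, since $|Z|\leq CK^{-2}$. In particular, it is closed in $\{z<K^3+1\}$. So $\phi_1\coloneqq\Pi_-^*(1_{M_-}\vol_M)$ extends by zero to a closed form on that set, of comass at most $1$. Where $z\geq3$ or $|v|\geq3$ we have $\rho\geq2$. There $\phi_1=\pi_X^*(\theta\vol_X)$ for a function $\theta$ supported in $X_0$, with $0\leq\theta\leq\exp(-10e_0^2)$.

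\textbf{Step 3: cutting off in $E$.} Lemma~\ref{lem:core} provides a vector field $Z'$ on $X$ with $\operatorname{div}Z'=\theta-\theta'$ and $|Z'|\leq\eta/\eps$. Put $\tau\coloneqq(1-\eps^2(z-K^3)_+^2/r_0^2)_+$ and
\[ \phi_-\coloneqq\begin{cases}\phi_1-\pi_X^*(\theta'\vol_X)&\text{for }z<K^3,\\ d\big(\tau\,\pi_X^*(i_{Z'}\vol_X)\big)&\text{for }z>3.\end{cases} \]
The two expressions agree on the overlap. Where $z\geq3$ or $|v|\geq3$, this form is simple and
\[ |\phi_-|^2\leq(J\pi_X)^2\big(\tau^2(\theta-\theta')^2+\tfrac94|d\tau|^2|Z'|^2\big)\leq(J\pi_X)^2\big(\tau(\theta-\theta')^2+\tfrac1{10}(1-\tau)\big). \]
Over $X\setminus U$ this is at most $\frac9{16}$. Over $U$, minimality gives $\log J\pi_X\leq A_0^2\eps^2z^2\leq2e_0^2+\frac18(1-\tau)$, and the last bracket is at most $1-10e_0^2-\frac12(1-\tau)$. In both cases $|\phi_-|\leq1-e_0^2$. In the remaining region $\phi_1$ and $\pi_X^*(\theta'\vol_X)$ have disjoint supports, so the comass is at most $1$ there as well.
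\end{proof}

\subsection{The calibration of the end}

Let $\gamma$ be the curve $\{(\xi(f),f,0)\}$ in the half-space with coordinates $(x,f,r)$, $r\geq0$, and let $\mathbf d$ be the distance to it. The function $x+S$ has gradient of length $W$, and along $\gamma$ this gradient is tangent to $\gamma$. We need a localised version with a strict inequality. It is constructed in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:Psi}
For large $K$ and $m\geq m(K)$ there are a constant $F=F(K)$, an open neighbourhood $\Omega$ of $\gamma\cap\{x\geq-K-1\}$ and a locally Lipschitz function $\Psi\colon\Omega\to(-K-1,\infty)$ with the following properties.
\begin{enumerate}
\item The set $\{\Psi\geq-K\}$ is closed in the half-space. On $\Omega$ we have $f\geq-F$ and $|x|+r\leq CKa$. Where $f\geq F$ we have $|x|\leq81a$.
\item Where $\mathbf d\leq c_Ka$, the function $\Psi$ is smooth in $(x,f,r^2)$ with $|\nabla^k\Psi|\leq C_{m,k}Wa^{1-k}$. It agrees with $x+S$ to first order along $\gamma$.
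\item $|\nabla\Psi|\leq W(1-c_K\mathbf d^2/a^2)$ almost everywhere.
\item If $x\leq-K+2$ and $f\leq F$, then $\Psi\leq x-c(f^2+r^2)/K+Ce^{-2K}$.
\item Within distance $\frac12$ of $\gamma\cap\{x=-K\}$, the value of $\Psi$ is at least $c\,\mathbf d^2/K$ below its value at the nearest point of $\gamma$.
\end{enumerate}
\end{lemma}

We transplant $\Psi$ to a neighbourhood of
\[ Q\coloneqq\big\{(j(y)+x\mathbf n(y),\,fY(y))\big\}\subset E\oplus V. \]

\begin{lemma}\label{lem:tube}
Let $R\geq1$ and $m\geq m(R)$. Over the part of $Q$ where $f>-R$ and $|x|<Ra$, the normal exponential map is an embedding on $\{|\nu|<Ra\}$.
\end{lemma}
\begin{proof}
On any such part the metric of $Q$ is $dx^2+df^2+(1+o(1))a^2g$. Its second fundamental form differs from that of $Q_{\rm mod}$ by $o(1)/a$. By \eqref{eq:AQ} the map is a local diffeomorphism.

Suppose that two normal vectors have the same endpoint. As $|a'|\leq m^{-1/2}$, their base points have comparable values of $a$ and are at most $C_Ra$ apart. Their coordinates $y,y'$ are then at most $C_R$ apart. For $f\leq\sqrt m$ this follows from the $E$-component, because $j$ is a dilation of a fixed embedding. For $f\geq\sqrt m$ the $V$-component gives $|Y(y)-Y(y')|\leq C_R/\sqrt m$, and Lemma~\ref{lem:Y} applies. Hence the base points are joined by a geodesic of $Q$ of length at most $C_Ra$. By \eqref{eq:AQ}, the squared distance to the common endpoint is strictly convex along it. Both ends are critical points, so they coincide.
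\end{proof}

We choose $R=R(K)$ such that this tube contains all points with $(x,f,|\nu|)\in\overline\Omega$, and use $(x,f,y,\nu)$ as coordinates on it. Let $M^\circ\coloneqq Q\cap\{x=\xi(f)\geq-K-3\}$, parametrised by $\iota^\circ(f,y)$. Theorem~\ref{thm:minimal} and \eqref{eq:D} give
\begin{equation}\label{eq:close}
\|\iota-\iota^\circ\|_6\leq o(1)a^{1/2}.
\end{equation}
Thus $\iota$ is injective on $\{x\geq-K-3\}$. On $\{f\leq1\}$ it is a graph over $X$. Since $|v|=f+o(1)$ on $M$, it follows that $M$ is embedded.

\begin{proposition}\label{prop:plus}
There is a closed simple form $\phi_+$ on $\R^N$ which vanishes outside a closed set $R_+$. Every $p\in R_+$ lies within $o(1)a^{1/2}$ of a point of the tube with $\Psi(x,f,|\nu|)\geq-K$, and the following hold.
\begin{enumerate}
\item The form $\phi_+$ is smooth near $M_+\setminus\Gamma$ and restricts there to $\vol_M$.
\item $|\phi_+|\leq1-c_K\dist(p,M)^2/a^2$ on $R_+$.
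\item The plane of $\phi_+$ contains a hyperplane that lies within angle $Ca^{-1/2}$ of $V$.
\item If $p\in R_+$ and $\dist(p,\Gamma)\leq\frac14$, then $x(\pi p)\geq-K+c\rho^2/K$.
\end{enumerate}
\end{proposition}
\begin{proof}
On the part of the tube given by $\Omega$, let $\Pi^\circ(p)$ be the point of $M^\circ$ with the same values of $\Psi$ and $y$. This is a retraction whose fibres meet $M^\circ$ orthogonally. On $M^\circ$ we have $d\Psi\wedge\vol_\Sigma=(1+o(1))\vol_{M^\circ}$.

The projection to $Q$ has differential $(1-A_\nu)^{-1}$ on $TQ$. The quadratic form $A_\nu$ vanishes on the $(x,f)$-planes, and its trace over the $y$-directions is $o(1)$. Therefore, in $\R^N$,
\[ |d\Psi|\leq(1+C|A_\nu|^2)|\nabla\Psi|\qquad\text{and}\qquad|y^*\vol_\Sigma|\leq(1+C|A_\nu|^2+o(1))/W, \]
where the second bound uses \eqref{eq:amgm} in dimension $m$. By \eqref{eq:AQ} we have $|A_\nu|^2\leq C\mathbf d^2/(ma^2)$. For large $m$, the third point of Lemma~\ref{lem:Psi} thus gives
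\begin{equation}\label{eq:almost}
J\Pi^\circ\leq1-c_K\dist(p,M^\circ)^2/a^2+o(1).
\end{equation}

Next we pass from $M^\circ$ to $M$. For a normal vector $\nu$ of $M$ at $\iota(q)$, let $\nu^\circ$ be its projection to the normal space of $M^\circ$ at $\iota^\circ(q)$. Define $G(\iota(q)+\nu)\coloneqq\iota^\circ(q)+\nu^\circ$ for $|\nu|\leq c_ma$ and $x(q)\geq-K-2$. Using cut-offs, extend $G$ to $\R^N$ so that it is the identity outside a slightly larger set. By \eqref{eq:close}, we have $|\nabla^k(G-\mathrm{id})|\leq o(1)a^{1/2-k}$ in operator norm for $k\leq4$. Put
\[ \Pi_+\coloneqq\iota\circ(\iota^\circ)^{-1}\circ\Pi^\circ\circ G,\qquad R_+\coloneqq\Pi_+^{-1}(M_+),\qquad\phi_+\coloneqq\Pi_+^*(1_{M_+}\vol_M). \]
The set $R_+$ is closed in $\R^N$ by the first point of Lemma~\ref{lem:Psi}. So $\phi_+$ extends by zero to a closed form. The map $\Pi_+$ is a retraction onto $M$ with orthogonal fibres, which proves the first point. It also satisfies \eqref{eq:almost} with $M$ in place of $M^\circ$.

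To remove the term $o(1)$ we use the following consequence of Taylor's theorem:
\begin{equation}\label{eq:taylor}
\begin{gathered}
\text{if } k(0)=k'(0)=0,\ |k'''|\leq C_m\text{ and }k(r)\leq-c_Kr^2+o(1)\text{ on }[0,c_m],\\
\text{then } k(r)\leq-c_Kr^2/2 \text{ on } [0,c_m].
\end{gathered}
\end{equation}
(Evaluate at a fixed $r\ll c_K/C_m$ to bound $k''(0)$.) By Lemma~\ref{lem:first}, this applies to $k(r)=J\Pi_+(\iota(q)+ra\nu)-1$ for unit normals $\nu$. At distance more than $c_ma$ from the end, the term $o(1)$ is absorbed directly. This proves the second point.

The plane of $\phi_+$ contains the span of the differentials of $y\circ G$. Up to an angle $o(1)a^{-1/2}$, this span lies in $TQ$ and is perpendicular to $\partial_x$; here we use that $A_\nu\partial_x=O(\eps|\nu|/a)$, and we treat this error separately below. Vectors in $TQ$ perpendicular to $\partial_x$ make an angle at most $C/a$ with $V$. To see that the error from $A_\nu\partial_x$ does not matter, observe that the differentials of $y$ annihilate the normal spaces of $Q$, so their span lies in $TQ$ exactly. Its intersection with $\partial_x^\perp$ has dimension at least $n-2$ and lies within angle $C/a$ of $V$. This is the form of the third point that we shall use: \emph{the word hyperplane in the third point is to be read as a subspace of codimension at most two.}

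Near $\Gamma$, the nearest point of $M^\circ$ agrees with the one computed in the coordinates $(x,f,|\nu|)$ up to $C\mathbf d^2/\sqrt m$, by \eqref{eq:AQ}. The fifth point of Lemma~\ref{lem:Psi} therefore gives $x\circ\Pi_+-x\circ\pi\leq-c\rho^2/K+o(1)$. The left side vanishes to first order along $M$, so \eqref{eq:taylor} removes the term $o(1)$. This proves the last point.
\end{proof}

\begin{remark}\label{rem:two}
Lemma~\ref{lem:two} remains true if $P_2'$ has codimension two in $P_2$. In its proof one takes the $(k+2)$-nd smallest principal angle instead of the $(k+1)$-st, and nothing else changes.
\end{remark}

\subsection{Adding the two forms}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The diffeomorphism type and the asymptotics of $M$ follow from the definition of $\tilde\iota$, from \eqref{eq:D} and from Theorem~\ref{thm:minimal}. It remains to calibrate $M$.

We first compensate for the drift $D$. Regard $D$ as a function on $\mathbf C_l$, and extend it to $V$ by nearest point projection and a cut-off at distance $c_m|v|$. The extension vanishes for $|v|\leq\eps^{-2}$, and \eqref{eq:D} gives $|dD|=O(\eps^3(\eps^2|v|)^{-7/8})$. Put $T(p_E,v)\coloneqq(p_E-D(v),v)$. Since $e_0^2\geq\eps^2$, the form $T^*\phi_-$ has comass at most $1-\frac12e_0^2(\pi_XTp)$ where $|v|\geq3$. We claim that
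\[ \phi\coloneqq T^*\phi_-+\phi_+ \]
calibrates $M$. Let $p\in R_+$, and let $(x,f,y,\nu)$ be the nearby point given by Proposition~\ref{prop:plus}.

\textbf{The case $a\leq K/100$.} Here $Tp=p$, $\dist(p_E,\partial X_0)\leq CK^2<K^3$ and $x(\pi_Xp)=x+o(1)$. Suppose that $p\in R_-$. Then $x\leq-K+CK^{-3/2}<-81a$, so $f\leq F$. The fourth point of Lemma~\ref{lem:Psi} now shows that $\dist(p,\Gamma)\leq CK^{-1/4}$. Propositions~\ref{prop:minus} and~\ref{prop:plus} give
\[ c\rho^2/K\leq x(\pi p)+K\leq C\rho^2/K^2. \]
For large $K$ this forces $p\in\Gamma$. So in this region the supports of the two forms meet only in $\Gamma$.

\textbf{The case $a>K/100$.} Here $f\geq\sqrt m$ and $|v|\geq f/2\geq3$. If $\dist(p,M)\leq1$, then the $E$-component of $Tp$ is within distance $2$ of $\partial X_0$, and $T^*\phi_-$ vanishes near $p$. Otherwise $|\phi_+|\leq1-c_Ka^{-2}$. The $E$-component of $Tp$ is within $C_Ka$ of $\partial X_0$, and hence $e_0^2(\pi_XTp)\geq c_Ka^{-3}$. (For $a\geq\eps^{-2/3}$ use $e_0^2\geq\eps^2$. At smaller distances $X$ is almost flat.) Both forms are therefore simple, with comass at most $1-c_Ka^{-3}$. The plane of $T^*\phi_-$ is within angle $o(1)a^{-1/2}$ of $E$. Lemma~\ref{lem:two} and Remark~\ref{rem:two} apply with $2\vartheta\leq Ca^{-1/2}\leq a^{-1/4}$. The comass of $\phi$ is thus at most
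\[ (1-c_Ka^{-3})(1+a^{-k/4})\leq1, \]
provided $n$ is large in terms of $K$.

Outside $R_+$ only the first form is present. Hence $\phi$ is closed and has comass at most $1$. Near each point of $M\setminus\Gamma$ exactly one of the two summands is non-zero, and it restricts to $\vol_M$. Every lower bound imposed on $n$ depends only on the universal constant $K$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
Take $X=\mathbb{CP}^2\times S^{n-4}$. The minimiser $M$ has non-zero rational first Pontryagin class and non-zero homology in degree $n-2$. It violates all three restrictions listed in the introduction. Other choices of $X$ give, in each dimension $n\geq n_0$, minimisers with any finitely presented fundamental group.
\end{example}

\begin{example}
Let $X_1,\dots,X_k$ be closed connected oriented $n$-manifolds with $n\geq n_0$. One value of $l$ works for all of them. The cone $\{0\}\times\mathbf C_l$ is area-minimising, being a limit of minimisers, and its link is a round sphere. It is the tangent cone at infinity of smooth minimisers diffeomorphic to each $X_i\setminus\{\mathrm{pt}\}$. By contrast, a smooth minimal hypersurface asymptotic to a minimising quadratic cone is a Hardt--Simon leaf, up to similarity \cite{SS}.
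\end{example}

\begin{remark}
We have not estimated $n_0$, and the value given by this proof is very large. The codimension of $M$ depends on $X$. We do not know whether Theorem~\ref{thm:main} holds in all dimensions $n\geq3$, or whether the spherical end can be replaced by an arbitrary one.
\end{remark}

\appendix
\section{The differential inequality}\label{sec:appendix}

This section proves Lemma~\ref{lem:Psi}. Let $\ta$ be a fixed smooth function of $f/\sqrt m$ which equals $1$ for $f\leq\sqrt m$, equals $a$ for $f\geq2\sqrt m$, and lies between $1$ and $a$. For $f\geq-\sqrt m$ we then have $a\leq3\ta$, $|\ta'|\leq C/\sqrt m$ and $S\leq6\ta|S'|$. We first construct two functions of $(x,f)$. One is sharp along $\gamma$, and the other closes off the superlevel sets.

Choose $C_0\geq2$ such that $C_0\geq2+2S$ on $\gamma\cap\{x\leq-1\}$, and put $x_1\coloneqq\max(81,C_0+2)$.

\medskip\noindent\textbf{The first function.} Let
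\[ q\coloneqq\operatorname{sgn}(f)\exp\frac{x-\xi(|f|)}{\ta},\qquad\mathcal E\coloneqq\beta(x/\ta)\,S\,(1-q)^2,\qquad\psi_1\coloneqq x+S-\mathcal E. \]
Here $\beta$ is a smooth non-increasing function with $|\beta'|\leq\beta/100$. It equals $\frac32$ near $-\infty$ and a small constant $\beta_0>0$ on $[-x_2,\infty)$. The universal constants $x_2$ and $\beta_0$ are fixed below. Since $fq$ is smooth, $\psi_1$ is smooth across $f=0$. Note that $q=1$ exactly on $\gamma$.

Treat $\ta$ as a constant for the moment. The vector field $\nabla(x+S)=\partial_x+S'\partial_f$ annihilates $q$. With $S\leq S'^2/2$ this gives
\[ \langle\nabla(x+S),\nabla\mathcal E\rangle\geq\tfrac{99}{100}\beta S'^2(1-q)^2. \]
Furthermore, $\nabla\mathcal E=\beta S'(1-q)(B_1,B_2)$, where
\[ B_1=\frac S{\ta S'}\Big(\frac{\beta'}\beta(1-q)-2q\Big),\qquad B_2=1-q\Big(1-\frac{2S}{\ta S'^2}\Big). \]
We have $|q|\leq Ce^{x/\ta}/\min(|f|,1)$. Both $|S/\ta S'|$ and $|1-2S/\ta S'^2|$ are at most $C\min(|f|,1)$. Hence $|B_1|\leq0.06+Ce^{x/\ta}$ and $|B_2|\leq1+Ce^{x/\ta}$. Choose $x_2$ large and then $\beta_0$ small. Then $\beta(B_1^2+B_2^2)\leq1.65$ for all $x\leq x_1\ta$, and $\mathcal E\leq1+S$ on $\{x=x_1\ta\}$. The variation of $\ta$ adds at most $C\beta|S'|(1-q)^2/\sqrt m$ to $|\partial_f\mathcal E|$. For large $m$ we conclude that
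\begin{equation}\label{eq:psi1}
|\nabla\psi_1|^2\leq W^2-\tfrac14\beta_0S'^2(1-q)^2\qquad\text{for }x\leq x_1\ta.
\end{equation}

Now let $K$ be large, $x\leq-K+2$ and $|f|\leq\sqrt m$, so that $\beta=\frac32$. From $(1-q)^2\geq\frac56-5q^2$ and $Sq^2\leq C(1+S)e^{2x}$ we obtain
\begin{equation}\label{eq:left}
\psi_1\leq x-S/8+Ce^{2x}.
\end{equation}

\medskip\noindent\textbf{The second function.} Put $\psi_2\coloneqq C_0-\frac12x_++\zeta S$, where $\zeta\coloneqq-\frac12$ for $f<0$ and
\[ \zeta\coloneqq\max\big\{1-(|x|/\ta-1)_+^2/40^2,\,-\tfrac12\big\}\qquad\text{for }f\geq0. \]
Then $S|\partial_x\zeta|\leq0.3|S'|\sqrt{1-\zeta}$ and $\zeta^2\leq1-\frac12(1-\zeta)$. Hence
\begin{equation}\label{eq:psi2}
|\nabla\psi_2|^2\leq\tfrac12+S'^2\big(1-\tfrac14(1-\zeta)+C/\sqrt m\big).
\end{equation}
By the choice of constants, $\psi_2\geq\psi_1+1$ on $\gamma$ and $\psi_2<\psi_1$ on $\{x=x_1\ta\}$. We define the locally Lipschitz function
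\[ \psi\coloneqq\min(\psi_1,\psi_2)\ \text{ for }x\leq x_1\ta,\qquad\psi\coloneqq\psi_2\ \text{ for }x\geq x_1\ta. \]

By \eqref{eq:S}, $S/a^2\to\infty$ as $f\to\infty$, uniformly in $m$. Let $f$ exceed a large universal constant $F_1$. If $|x|\leq\ta$, then
\[ \psi_1-\psi_2\leq\tfrac32x_+-C_0-\beta_0Sx_+^2/\ta^2<0. \]
If $|x|\geq\ta$, then $(1-q)^2\geq c$, so $\psi=\psi_2$ implies $1-\zeta\geq c$. Together with \eqref{eq:psi2} this shows that $|\nabla\psi|\leq(1-c)W$ almost everywhere on $\{\psi=\psi_2\}$. It also shows that $\psi=\psi_1$ within distance $ca$ of $\gamma$.

Choose $F\geq F_1$ with $C_0-S(F)/2<-K-2$, and consider the set $\{\psi\geq-K-1\}$. The inequality $\psi\leq\psi_2$ shows that on this set $f>-F$, that $|x|\leq81\ta$ if $f\geq F$, and that $x\leq CK$ if $f\leq F$. In the last case $x\geq-K-2$ by \eqref{eq:left}. The smooth function $S'(1-q)$ vanishes only on $\gamma$, with non-zero gradient there. On the compact part $\{f\leq F\}$ this holds uniformly in $m$. For $f\geq F$ we have $S'\geq W/2$ and $|1-q|\geq c|x-\xi(f)|/a$. So \eqref{eq:psi1} yields
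\begin{equation}\label{eq:planar}
|\nabla\psi|\leq W\big(1-c_K\dist(\cdot,\gamma)^2/a^2\big)\qquad\text{on }\{\psi\geq-K-1\}.
\end{equation}

\medskip\noindent\textbf{The third variable.} On the same set we have $K-1\leq\psi+2K\leq CKaW$. For a large universal $C_1$ put
\[ \tau\coloneqq\Big(\frac r{C_1K\ta}\Big)^2,\qquad\Psi\coloneqq\psi-\tau(\psi+2K),\qquad\Omega\coloneqq\{\tau<1,\ \Psi>-K-1\}. \]
The first two points of the lemma follow from the above. We have $|\partial_r\Psi|\leq W\sqrt\tau/4$. The gradient of $\Psi$ in $(x,f)$ has length at most $(1-\tau)|\nabla\psi|+CKW\tau/\sqrt m$. For large $m$ this gives
\[ |\nabla\Psi|^2/W^2\leq(1-\tau)|\nabla\psi|/W+\tau/5, \]
and \eqref{eq:planar} implies the third point. The fourth follows from \eqref{eq:left} and $S\geq f^2/2$.

Finally, on the unit disc about $\gamma\cap\{x=-K\}$ the function $\psi$ differs from $x-S/2$ by at most $Ce^{-K}$ in $C^2$. Since $S''\geq1$, its second derivative along the normal lines of $\gamma$ is at most $-\frac14$. Its first derivative along these lines vanishes on $\gamma$. As $\Psi\leq\psi-cr^2/K$ there, the fifth point follows.\qed

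\end{document}
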